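\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{constr}[equation]{Construction}

\newcommand{\Pp}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Oc}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Quadrics and cubics containing a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equations of a general curve of genus $g$, embedded in $\Pp^r$ by a general complete linear series of degree $d$. Using degenerations to unions of lines, conics and canonical curves of genus five, we prove that the quadrics containing the curve have the least possible number of linear syzygies. In particular, the ideal of the curve is generated by quadrics if and only if $(2r-1)d-r(g-1)\leq r(r+1)(r+2)/3$. We also count the minimal generators whenever the curve is projectively normal. Finally we give an application to Koszul divisors on the moduli space of curves.
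\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The subject of this paper is a classical question: when is the homogeneous ideal of a general curve in projective space generated by quadrics? This is the case for general canonical curves of genus $g\geq5$, by Petri's theorem, and for all linearly normal curves of degree $d\geq 2g+2$ (cf.\ \cite{SD}). A general curve, however, has projectively normal embeddings of much smaller degree.

Fix integers
\[
r\geq3,\qquad s\geq0,\qquad g\geq s(r+1),
\]
and set $d=g+r-s$. Let $\HH_{s,g}$ be the unique component of the Hilbert scheme of non-degenerate curves of degree $d$ and genus $g$ in $\Pp^r$ which dominates $\mathcal M_g$. Its general point is a general curve $C$, embedded by a general complete linear series with $h^1(\Oc_C(1))=s$. Let $V=H^0(\Oc_{\Pp^r}(1))$, and let $I_m(C)$ be the space of forms of degree $m$ vanishing on $C$. The Hilbert function of $C$ is given by Larson's maximal rank theorem \cite{La}. We will only use the case of quadrics.

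\begin{theorem}[cf.\ \cite{B2,JP,La}]\label{thm:mrc}
For the general curve $C$ in $\HH_{s,g}$ one has $\dim I_2(C)=\max\{\delta,0\}$, where
\[
\delta=\binom{r+2}{2}-(2d+1-g)=\binom r2-(g-2s).
\]
\end{theorem}

The Hilbert function does not determine the generators of the ideal. For that one needs the rank of the multiplication map
\[
\mu\colon I_2(C)\otimes V\to I_3(C).
\]
When $\delta\geq0$, the dimension of the source minus that of the target is
\begin{equation}\label{eq:sigma}
\begin{aligned}
\sigma=\sigma(s,g)&=\frac{r(r+1)(r+2)}{3}-(2r-1)d+r(g-1)\\
&=(r-1)\Bigl(\frac{r(r-2)}{3}-g+2s\Bigr)+s .
\end{aligned}
\end{equation}
We use this formula to define $\sigma$ in all cases.

One expects $\mu$ to have maximal rank. This is the first case, beyond Theorem \ref{thm:mrc}, of the problem of finding the Betti numbers of $C$. See \cite{W1,W2} for this problem and for partial results, and \cite{AF,FO} for related conjectures. Ballico \cite{B1} proved that $C$ is cut out by quadrics when $g$ is, roughly, at most $r^2/4$, whereas \eqref{eq:sigma} suggests the bound $r^2/3$. The generic secant theorem of Farkas and Kemeny \cite{FK} concerns a range in which $g$ is linear in $r$. If $r=3s+1$ and $g=s(3s+2)$, then $\sigma=0$, and the failure of $\mu$ to be an isomorphism defines one of the virtual Koszul divisors of Farkas \cite{Fa2}. As far as we know, this was known to be a true divisor only for $s=1$ and, by a computer calculation, for $s=2$ (cf.\ \cite{Fa1}).

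We prove that the expectation is correct, with no exceptions (cf.\ Constructions \ref{con:core}, \ref{con:X} and Propositions \ref{prop:X}, \ref{prop:skeleton} for the main steps):

\begin{theorem}\label{thm:main}
Let $r\geq3$, $s\geq0$ and $g\geq s(r+1)$, and let $C$ be the general curve in $\HH_{s,g}$. Then $\mu$ is surjective if $\sigma\geq0$ and injective if $\sigma\leq 0$.

Moreover,
\begin{itemize}
\item[(i)] if $\delta\geq0$, then $C$ is projectively normal, and its ideal is minimally generated by $\delta$ quadrics and $\max\{-\sigma,0\}$ cubics;
\item[(ii)] the ideal of $C$ is generated by quadrics if and only if $\sigma\geq0$, i.e.\ if and only if either $3(g-2s)\leq r(r-2)$, or $r=3s+1$ and $g=s(3s+2)$.
\end{itemize}
\end{theorem}

In terms of Koszul cohomology, at least one of $K_{2,1}(C,\Oc_C(1))$ and $K_{1,2}(C,\Oc_C(1))$ vanishes.

The idea of the proof is to place conics in independent planes and to raise the genus by attaching lines which join them. The ideal of such a curve is multigraded, so each graded piece of $\mu$ involves at most three of the planes. To raise the speciality, we deform a conic and four of the lines into a component of a canonical curve of genus five. Building curves with general moduli by attaching secant rational curves is a technique of Sernesi \cite{Se}, and the smoothing arguments go back to \cite{Se,HH}. The reduction to three blocks of dimension three is similar in spirit to the treatment of cubics by Brambilla and Ottaviani \cite{BO}.

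The paper is organized as follows. In \S\ \ref{S:prel} we fix notation and explain how reducible curves give bounds for the kernel of $\mu$. In \S\ \ref{S:links} we compute syzygies of small configurations of conics and lines. In \S\ \ref{S:constr} we assemble these configurations into curves of any genus, and in \S\ \ref{S:hilb} we show that these curves are limits of curves with general moduli. Section \ref{S:proof} contains the proof of Theorem \ref{thm:main}. In \S\ \ref{S:comments} we comment on two special cases.

\section{Notation and preliminaries}\label{S:prel}

We work over $\mathbb C$. We write $\Pp(V)$ for the projective space whose space of linear forms is $V$. If $V=\bigoplus V_i$, then $\Pp(V_i)$ is the subspace of $\Pp(V)$ on which the other summands vanish. A \emph{handle} of a curve is a line joining two of its points, called the \emph{ends} of the handle.

For a subspace $I\subset\Sym^2V$ we set
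\[
\kappa(I)=\dim\ker\bigl(I\otimes V\to\Sym^3V\bigr),
\]
and for a reduced curve $X$ we set $\kappa(X)=\kappa(I_2(X))$. Clearly $\kappa(X')\leq\kappa(X)$ if $X\subset X'$. We will often use \emph{semicontinuity} in the following form: if the limit of a family of subspaces $I_t$ is contained in $I$, then $\kappa(I_t)\leq\kappa(I)$ for general $t$. The same holds for the graded pieces of these kernels considered below.

\begin{lemma}\label{lem:delete}
If $\lambda$ is a handle of $X\subset\Pp^r$, then $\kappa(X)\leq\kappa(X\cup\lambda)+r-1$.
\end{lemma}

\begin{proof}
We may assume that $I_2(X)=I_2(X\cup\lambda)\oplus\langle Q\rangle$, with $Q|_\lambda\neq0$. The $r+1$ new products $Q\cdot V$ span a two-dimensional space on $\lambda$, whereas the old ones vanish on $\lambda$.
\end{proof}

We refer to \cite[\S\ 2]{Vo} for the standard results of Brill--Noether theory. There is a unique component of the space of non-degenerate maps to $\Pp^r$, of degree $d$ and genus $g$, which dominates $\mathcal M_g$. Its general member is an embedding, and this defines $\HH_{s,g}$. By the Gieseker--Petri theorem, the general curve $C$ in $\HH_{s,g}$ has $H^1(\T_{\Pp^r}|_C)=H^1(\Oc_C(2))=0$.

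\begin{lemma}\label{lem:green}
If $\delta\geq0$, then the general curve $C$ in $\HH_{s,g}$ is projectively normal, its ideal is generated in degree at most three, and $\dim I_3(C)=(r+1)\delta-\sigma$.
\end{lemma}

\begin{proof}
Set $L=\Oc_C(1)$. By Theorem \ref{thm:mrc}, $K_{0,2}(C,L)=0$. The inequalities $\delta\geq0$ and $g\geq s(r+1)$ give $s\leq r/2$, hence $s\leq r-2$. By Green's duality and vanishing theorems \cite[(2.c.6), (3.a.1)]{Gr}, $K_{p,m}(C,L)=0$ if $h^0(\omega_C\otimes L^{2-m})\leq r-1-p$. This applies for $p\leq1$ and $m\geq3$, which proves the first two assertions. The last one follows by Riemann--Roch.
\end{proof}

\begin{definition}
A reduced curve $X\subset\Pp^r$ is \emph{$(s,g)$-admissible} if it is contained in a curve parametrized by $\HH_{s,g}$.
\end{definition}

Admissibility is preserved under specialization. By semicontinuity, if $X$ is $(s,g)$-admissible and $C$ is general in $\HH_{s,g}$, then
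\begin{equation}\label{eq:semi}
\dim\ker\mu=\kappa(C)\leq\kappa(X).
\end{equation}

\begin{definition}
A \emph{comb} in $\Pp^r$ is a non-degenerate curve $D$ formed by a rational normal curve $R$ of degree $m$, the \emph{spine}, and by $r-m$ lines, the \emph{teeth}, meeting $R$ at distinct points. It comes with a set $\Delta$ of $r+2$ smooth \emph{marked points}, $m+2$ on the spine and one on each tooth.
\end{definition}

\begin{lemma}[cf.\ \cite{Se}]\label{lem:attach}
Let $X$ be $(s,g)$-admissible.
\begin{itemize}
\item[(i)] If $\lambda$ is a handle of $X$, then $X\cup\lambda$ is $(s,g+1)$-admissible.
\item[(ii)] Every comb $D$ has $H^1(\N_D(-\Delta))=0$. If $\Delta\subset X$, then $X\cup D$ is $(s+1,g+r+1)$-admissible.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (ii). On the spine $R\cong\Pp^1$, the bundle $\N_D|_R$ contains $\N_{R/\Pp^m}\cong\Oc(m+2)^{m-1}$. The quotient is obtained from $\Oc(m)^{r-m}$ by positive elementary transformations at the $r-m$ nodes, in independent directions, so it is $\Oc(m+1)^{r-m}$. Hence $H^1(\N_D(-\Delta)|_R)=0$. On a tooth, $\N_D$ contains $\Oc(1)^{r-1}$ with finite cokernel, so it has no $H^1$ after subtracting the node and the marked point. This gives $H^1(\N_D(-\Delta))=0$.

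The fibre powers of the universal curve over $\HH_{s,g}$ are irreducible, by flatness. So there is a family of general curves $C_t$ whose limit contains $X$, with sets $\Delta_t\subset C_t$ in linear general position which tend to $\Delta$. By the vanishing just proved, $D$ deforms to a curve $D_t$ containing $\Delta_t$.

The curve $D_t$ is linearly normal of genus $0$. Thus $H^1(\T_{\Pp^r}|_{D_t})=0$ and $H^0(\T_{\Pp^r}|_{D_t})=H^0(\T_{\Pp^r})$. Since $\Delta_t$ is a projective frame, it follows that $H^1(\T_{\Pp^r}|_{D_t}(-\Delta_t))=0$. Glue $C_t$ and $D_t$ along $\Delta_t$, and let $f$ be the natural map to $\Pp^r$. Then $H^1(f^*\T_{\Pp^r})=0$, so $f$ deforms along with any deformation of its source. Hence $C_t\cup D_t$ is $(s+1,g+r+1)$-admissible, and so is $X\cup D$.

The proof of (i) is the same, since $\T_{\Pp^r}|_\lambda(-2)$ has no $H^1$.
\end{proof}

\section{Syzygies of unions of conics and lines}\label{S:links}

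\begin{definition}
A \emph{link} between two vector spaces $A$ and $A'$ is a finite list of pairs $(a_j,b_j)\in\Pp(A)\times\Pp(A')$. The points $a_j,b_j$ are its \emph{ends}. We denote a link by the same letter as the space $Y\subset A\otimes A'$ of bilinear forms vanishing at its pairs.
\end{definition}

The letter $Z$, possibly with an index, denotes a three-dimensional space together with a conic $Q\subset\Pp(Z)$. We identify $Q$ with its equation. Unless otherwise stated, $Q$ is smooth and the ends of links in $\Pp(Z)$ are general points of $Q$.

Let $Y$ be a link between $A$ and $A'$, and let $J\subset\Sym^2A$. We set
\[
\beta(J;Y)=\dim\ker\bigl((Y\otimes A)\oplus(J\otimes A')\to\Sym^2A\otimes A'\bigr).
\]
Given links $Y_{12},Y_{23},Y_{31}$ between three spaces $A_1,A_2,A_3$, we denote by $\tau(Y_{12},Y_{23},Y_{31})$ the dimension of the kernel of
\[
(Y_{12}\otimes A_3)\oplus(Y_{23}\otimes A_1)\oplus(Y_{31}\otimes A_2)\to A_1\otimes A_2\otimes A_3 .
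\]

Suppose that $V=\bigoplus A_i$ and $I=\bigoplus J_i\oplus\bigoplus_{i<j}Y_{ij}$, with $J_i\subset\Sym^2A_i$. Splitting by multidegree, one has
\begin{equation}\label{eq:split}
\kappa(I)=\sum_i\kappa(J_i)+\sum_{i\neq j}\beta(J_i;Y_{ij})+\sum_{i<j<l}\tau(Y_{ij},Y_{jl},Y_{li}).
\end{equation}
Similarly, let $A=A_1\oplus A_2$ and $J=J_1\oplus J_2\oplus Y_{12}$. Let $Y=Y_1\oplus Y_2$ be a link between $A$ and $Z$ whose ends in $\Pp(A)$ lie in $\Pp(A_1)\cup\Pp(A_2)$. Then
\begin{equation}\label{eq:split2}
\beta(J;Y)=\beta(J_1;Y_1)+\beta(J_2;Y_2)+\tau(Y_{12},Y_1,Y_2).
\end{equation}

By semicontinuity, in each of the following lemmas it is enough to treat one specialization of the data.

\begin{lemma}\label{lem:conic}
Let $Y$ be a link between $A$ and $Z$ with $2\dim A$ pairs, whose ends in $\Pp(A)$ can be divided into two sets, each spanning $\Pp(A)$. Then $\beta(Q;Y)=0$.
\end{lemma}

\begin{proof}
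Specialize the ends on $Q$ to two points, one for each set. Then $Y=A\otimes z$, where $z$ is the equation of the chord through these points, and $Q\notin zZ$.
\end{proof}

\begin{lemma}\label{lem:333}
Let $Y_{12},Y_{23},Y_{31}$ be links of six pairs between $Z_1,Z_2,Z_3$. Then $\tau(Y_{12},Y_{23},Y_{31})=0$.

The same holds if $Q_1=\ell\cup\ell'$ is a pair of lines and the ends on $Q_1$ are general with the following distribution: $Y_{12}$ has two ends on $\ell$ and four on $\ell'$, and $Y_{31}$ has three or four ends on $\ell$ and the others on $\ell'$.
\end{lemma}

\begin{proof}
Choose bases $x_a$, $y_b$, $z_c$ of the three spaces, indexed by $\mathbb Z/3$, and set
\begin{gather*}
Y_{12}=\langle x_a(y_{a+1}-2y_{a+2})\rangle,\qquad
Y_{23}=\langle y_b(z_{b+1}-2z_{b+2})\rangle,\\
Y_{31}=\langle z_c(x_c-2x_{c+1})\rangle .
\end{gather*}
Each of these is a link of six pairs. For instance, $Y_{12}$ is obtained by pairing the $a$-th coordinate point with any two distinct points of the line $y_{a+1}=2y_{a+2}$. In each plane, take a general conic through the three coordinate points. It meets each of the three relevant lines in two distinct points, and we choose these as ends.

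For the second statement, take $\ell=\{x_0=2x_1\}$ and $\ell'=\{x_2=0\}$. One coordinate point lies on $\ell$ and two lie on $\ell'$, as required for $Y_{12}$. As ends of $Y_{31}$ take $\ell\cap\ell'$, another point of $\ell$, and the points where $\ell$ and $\ell'$ meet the lines $x_1=2x_2$ and $x_2=2x_0$. This is a specialization of both distributions.

The source and the target of the map defining $\tau$ have dimension $27$. So it suffices to prove that each monomial $x_ay_bz_c$ vanishes in the cokernel. Give it the type $ijk=(b-a,\,c-b,\,a-c+1)$, so that $i+j+k\equiv1 \pmod 3$. Write $t\to t'$ if in the cokernel each monomial of type $t$ is twice a monomial of type $t'$, this correspondence being bijective. The three links give respectively
\[
\begin{array}{lll}
100\to220,\quad&121\to211,\quad&112\to202;\\
010\to022,&112\to121,&211\to220;\\
001\to202,&211\to112,&121\to022.
\end{array}
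\]
Going repeatedly around the cycle $121\to211\to112\to121$, we find that each monomial of these types equals $2^N$ times itself for some $N>0$. Hence it vanishes. The other six types are connected to the cycle by the remaining arrows.
\end{proof}

\begin{lemma}\label{lem:233}
Let $\dim A=2$. For $i=1,2$, let $Y_i$ be a link between $A$ and $Z_i$ with four pairs, whose ends in $\Pp(A)$ are any four distinct points. Let $Y_{12}$ be a link of six pairs between $Z_1$ and $Z_2$. Then $\tau(Y_1,Y_2,Y_{12})=0$.
\end{lemma}

\begin{proof}
Identify $\Pp(A)$, $Q_1$ and $Q_2$ with $\Pp^1$, and take the pairs of $Y_1$ and $Y_2$ on the diagonal. Then $A\otimes Z_1\otimes Z_2$ is the space of forms of degree $(1,2,2)$ on $(\Pp^1)^3$. The spaces $Y_1\otimes Z_2$ and $Y_2\otimes Z_1$ have dimension $6$. Their sum is the kernel of the restriction to the small diagonal, which has dimension $12$.

Now take three distinct points $a_i\in\Pp^1$, with equations $l_i$, and let $Y_{12}$ consist of the pairs $(a_i,a_j)$, $i\neq j$. A basis of $Y_{12}$ restricts to the quartics $l_2^2l_3^2$, $l_3^2l_1^2$, $l_1^2l_2^2$. In a relation among them the $i$-th coefficient is divisible by $l_i^2$, so there is no relation with linear coefficients.
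\end{proof}

Next we explain how to bound $\beta(J;Y)$ for $J\subset\Sym^2A$ and a link $Y$ between $A$ and $Z$. Let $\Phi\subset A\otimes A$ be the preimage of $J$. For $\varphi\in\Phi$ and $a\in\Pp(A)$, let $\varphi(a)\in A$ be obtained by evaluating the first factor at $a$. If $z_1,z_2,z_3$ is a basis of $Z$, then $\beta(J;Y)$ is the dimension of the space of triples $(\varphi_1,\varphi_2,\varphi_3)\in\Phi^3$ such that
\begin{equation}\label{eq:phi}
\sum_{c=1}^3 z_c(b_j)\,\varphi_c(a_j)=0\qquad\text{for all }j.
\end{equation}

The conic $Q$ does not appear in \eqref{eq:phi}. Since five general points lie on a smooth conic, we may specialize the $b_j$ to any configuration with at most five distinct points. For a finite set $\Sigma\subset\Pp(A)$, put
\[
W(\Sigma)=\{\varphi\in\Phi:\varphi(a)=0\text{ for all }a\in\Sigma\}.
\]
If we pair the points of a set $\Sigma_c$ with the $c$-th coordinate point of $\Pp(Z)$, the corresponding equations \eqref{eq:phi} say that $\varphi_c\in W(\Sigma_c)$.

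\begin{lemma}\label{lem:small}
Let $Y$ be a link between $A$ and $Z$.
\begin{itemize}
\item[(i)] If $\dim A=2$ and $Y$ has at least three distinct ends in $\Pp(A)$, then $\beta(0;Y)=0$.
\item[(ii)] Let $\dim A=3$, and let $Y$ have six general ends on a pair of lines $Q'\subset\Pp(A)$. If there are three on each line, then $\beta(Q';Y)=0$. If there are four on one line and two on the other, then $\beta(Q';Y)\leq1$. In both cases $\beta(0;Y)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Take each $\Sigma_c$ to be one point in (i) and two points in (ii). It spans a hyperplane $u_c=0$ of $\Pp(A)$, and $W(\Sigma_c)=\{u_c\otimes u:u_cu\in J\}$. This space is zero, unless $J=\langle Q'\rangle$ and $u_c$ divides $Q'$, when it has dimension one. The exception can be avoided for all $c$ in the first case of (ii), and for all but one $c$ in the second.
\end{proof}

\section{Reducible curves with few syzygies}\label{S:constr}

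Our curves consist of a small curve, the \emph{core}, and of any number of blocks, each of which raises $r$ by three. We begin with the cores.

\begin{constr}\label{con:core}
{\em A core is one of the following curves $C_0\subset\Pp(U)$, where $n_0=\dim U$:
\begin{itemize}
\item[(a)] a line $\ell$, with $n_0=2$;
\item[(b)] a smooth conic, with $n_0=3$;
\item[(c)] two skew lines $\ell$ and $C_1$, joined by two general handles $m_1,m_2$, with $n_0=4$;
\item[(d)] a line $\ell$ and a smooth conic $C_1$ in a complementary plane, joined by three general handles $m_1,m_2,m_3$, with $n_0=5$;
\item[(e)] a general complete intersection $C_1$ of three quadrics in a hyperplane of $\Pp^5$, a general line $\ell$ through a general point $p\in C_1$, and two general handles $m_1,m_2$ joining $\ell$ to $C_1$, with $n_0=6$.
\end{itemize}}

In cases (c), (d), (e) the \emph{augmented core} $C_0^+$ is obtained by adding one more general handle joining $\ell$ to $C_1$. We set $J=I_2(C_0)$ and $J^+=I_2(C_0^+)$.

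We consider two kinds of links between $U$ and $Z$. Both have $2n_0$ pairs, and their ends on $C_0$ are general with the following distribution.
\[
\begin{array}{c|l|l}
&\text{ordinary link}&\text{special link}\\ \hline
\text{(a)}&\text{not used}&4\text{ on }\ell\\
\text{(b)}&6\text{ on }C_0&\text{not used}\\
\text{(c)}&3\text{ on }\ell,\ 3\text{ on }C_1,\ 1\text{ on }m_1,\ 1\text{ on }m_2&4\text{ on }\ell,\ 3\text{ on }C_1,\ 1\text{ on }m_1\\
\text{(d)}&3\text{ on }\ell,\ 6\text{ on }C_1,\ 1\text{ on }m_1&4\text{ on }\ell,\ 6\text{ on }C_1\\
\text{(e)}&3\text{ on }\ell,\ 9\text{ on }C_1&4\text{ on }\ell,\ 8\text{ on }C_1
\end{array}
\]
Except in case (b), each of these specializes to a \emph{standard} link, i.e.\ one with four distinct ends on $\ell$ and $2n_0-4$ on $C_1$. It suffices to slide ends along the handles or, in case (e), to move one end to $p$.
\end{constr}

\begin{remark}\label{rem:double}
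Consider a line $\ell$ and a conic $Q$ in a complementary plane of $\Pp^4$. Let $Y^0$ be a link of four general pairs between them. It cuts on $\ell\times Q$ a pencil of curves of type $(1,2)$, whose base points are exactly the four pairs. So the net $\langle Q\rangle\oplus Y^0$ defines a complete intersection curve $B^0$. It consists of $Q$, of four handles and of a double structure on $\ell$.

By flatness, any finite set of points of a complete intersection curve is a limit of points of general complete intersections. Likewise, points of $Q\subset B^0$ are limits of points, not on $\ell$, of general complete intersections containing $\ell$.
\end{remark}

\begin{proposition}\label{prop:core}
Let $Y$ and $Y'$ be ordinary or special links between $U$ and $Z$, $Z'$ respectively. Let $Y''$ be a link of six pairs between $Z$ and $Z'$.
\begin{itemize}
\item[(i)] One has $\beta(Q;Y)=0$ and $\tau(Y,Y',Y'')=0$.
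\item[(ii)] The numbers $\kappa(J)$ and $\beta(J;Y)$ are at most as follows:
\[
\begin{array}{l|ccccc}
&\mathrm{(a)}&\mathrm{(b)}&\mathrm{(c)}&\mathrm{(d)}&\mathrm{(e)}\\ \hline
\kappa(J)&0&0&0&2&1\\
\beta(J;Y),\ Y\text{ ordinary}&-&0&0&2&0\\
\beta(J;Y),\ Y\text{ special}&0&-&1&3&1
\end{array}
\]
\item[(iii)] One has $\kappa(J^+)=\beta(J^+;Y)=0$.
\end{itemize}
In case {\rm (c)}, assertions {\rm (i)} and {\rm (iii)} also hold for general standard links.
\end{proposition}

\begin{proof}
\emph{Step 1: proof of (i).} In case (b), use Lemmas \ref{lem:conic} and \ref{lem:333}. In the other cases specialize to standard links. Then Lemma \ref{lem:conic} gives $\beta(Q;Y)=0$.

Let $U'\subset U$ be the space of forms vanishing on $\ell$. The intersection $Y\cap(U'\otimes Z)$ is the link defined by the ends on $C_1$, projected from $\ell$. The image of $Y$ in $(U/U')\otimes Z$ is contained in the link defined by the four ends on $\ell$. The same holds for $Y'$. Hence $\tau$ is at most the sum of the corresponding numbers for $U/U'$ and for $U'$.

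The first of these vanishes by Lemma \ref{lem:233}. The second vanishes by Lemma \ref{lem:233} in case (c), and by Lemma \ref{lem:333} in case (d). In case (e), specialize $C_1$ to the curve
\[
x_0x_2=x_1x_3=x_4(x_0+x_1+x_2+x_3)=0
\]
and $p$ to $(0:0:0:0:1)$. Put four ends of each link on each of the lines $x_2=x_3=x_4=0$ and $x_0=x_1=x_4=0$. These lines project from $\ell$ to two skew lines of $\Pp(U')\cong\Pp^3$, and Lemma \ref{lem:233} applies to both.

\smallskip
\emph{Step 2: cases (a) and (b) of (ii).} These follow from Lemmas \ref{lem:small}(i) and \ref{lem:conic} respectively.

\smallskip
\emph{Step 3: case (e) of (ii) and (iii).} Write $U=Z_1\oplus Z_2$, where $Q_1=\ell\cup\ell'$ is a pair of lines and $Q_2$ is smooth. Specialize $C_1$ to the curve $B^0$ of Remark \ref{rem:double}, built on $\ell'$ and $Q_2$. Specialize $p$ to $\ell\cap\ell'$, and the ends of $m_1,m_2$ on $C_1$ to general points of $Q_2$. The limit of $J$ is contained in
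\[
\langle Q_1\rangle\oplus\langle Q_2\rangle\oplus Y_{12},
\]
where $Y_{12}$ has two ends on $\ell$ and four on $\ell'$. By \eqref{eq:split} and Lemmas \ref{lem:conic} and \ref{lem:small}(ii), one has $\kappa(J)\leq1$.

Specialize six ends of $Y$ on $C_1$ to $Q_2$, and the others to $\ell'$. In \eqref{eq:split2}, the second term vanishes by Lemma \ref{lem:conic} and the third by Lemma \ref{lem:333}. By Lemma \ref{lem:small}(ii), the first is $0$ if $Y$ is ordinary and at most $1$ if $Y$ is special.

For $J^+$, specialize the extra handle to a line joining $\ell$ to $\ell'$. This removes the summand $\langle Q_1\rangle$, and then all the terms vanish by the same lemmas.

\smallskip
\emph{Step 4: cases (c) and (d), first part.} Write $U=U_0\oplus U_1$, with $\ell=\Pp(U_0)$ and $C_1\subset\Pp(U_1)$. Let $p_j\in\ell$ and $q_j\in C_1$ be the ends of $m_j$. Then $J=I_2(C_1)\oplus Y_{01}$, where $I_2(C_1)\subset\Sym^2U_1$ and $Y_{01}$ is the link of the pairs $(p_j,q_j)$. In case (c), $J$ is a pencil without fixed part, so $\kappa(J)=\kappa(J^+)=0$.

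Consider case (d). By \eqref{eq:split} and Lemmas \ref{lem:conic} and \ref{lem:small}(i), $\kappa(J^+)=0$. If $Y$ is standard, then \eqref{eq:split2} and Lemmas \ref{lem:small}(i), \ref{lem:conic}, \ref{lem:233} give $\beta(J^+;Y)=0$. This proves (iii) in case (d).

Now $J=J^+\oplus\langle f\rangle$, where $f$ is a bilinear form which does not vanish at the fourth pair. Hence $\beta(J;Y)\leq\dim Z=3$. Moreover $\beta(0;Y_{01})=0$ by Lemma \ref{lem:small}(i). The three products $f\cdot U_1$ do not all vanish at the fourth pair, so they contribute at most two syzygies. Thus $\kappa(J)\leq2$.

\smallskip
\emph{Step 5: cases (c) and (d), second part.} Let $\Sigma$ consist of a general point of $\ell$ and of $\dim U_1-1$ general points of $C_1$. The forms vanishing on $\Sigma$ are spanned by some $u_0\in U_0$ and $u_1\in U_1$. Set $t_j=u_1(q_j)/u_0(p_j)$. Comparing multidegrees, one sees that $W(\Sigma)$ consists of the tensors
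\[
\varphi=u_0\otimes x+u_1\otimes y,\qquad x\in U_1,\ y\in U_0,\qquad x(q_j)=-t_j\,y(p_j)\ \text{ for all }j.
\]
The points $q_j$ form a basis of $U_1^*$. So $y$ is arbitrary and determines $\varphi$, and $\dim W(\Sigma)=2$.

Let $a=p_i+q_i$ be a general point of $m_i$. Then $\varphi(a)=u_1(q_i)(y+x/t_i)$. If $\Sigma'$ is another general set of the same kind, then $t_j/t_i\neq t'_j/t'_i$ for $j\neq i$. Therefore, for $\varphi\in W(\Sigma)$ and $\varphi'\in W(\Sigma')$,
\begin{equation}\label{eq:handle}
\varphi(a)+\varphi'(a)=0\ \Longrightarrow\ y'=\gamma y\ \text{ and }\ y(p_j)=0\text{ for all }j\neq i,
\end{equation}
where $\gamma\neq0$ is a constant.

Pair three general sets $\Sigma_1,\Sigma_2,\Sigma_3$ of this kind with the coordinate points of $\Pp(Z)$, so that $\varphi_c\in W(\Sigma_c)$ in \eqref{eq:phi}. We choose the remaining pairs as follows.

\begin{itemize}
\item \emph{Case (d), $Y$ ordinary.} Pair the end on $m_1$ with $(1:1:0)$. By \eqref{eq:handle}, $y_1$ vanishes at $p_2$ and $p_3$. Hence $\varphi_1=\varphi_2=0$, and $\beta(J;Y)\leq\dim W(\Sigma_3)=2$.
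\item \emph{Case (c), $Y$ ordinary.} Pair the ends on $m_1$ and $m_2$ with $(1:1:0)$ and $(0:1:1)$. By \eqref{eq:handle}, $y_2$ vanishes at $p_2$ and $p_1$. Hence all the $\varphi_c$ vanish.
\item \emph{Case (c), $Y$ special.} Pair the fourth end on $\ell$ with $(1:0:0)$. This gives $x_1=0$, hence $\varphi_1=0$. Pair the end on $m_1$ with $(0:1:1)$. By \eqref{eq:handle}, $\beta(J;Y)\leq1$.
\end{itemize}

It remains to prove $\beta(J^+;Y)=0$ in case (c), and we may assume that $Y$ is standard. The unique quadric in $J^+$ does not contain the line spanned by $\Sigma$. So $W(\Sigma)$, computed now with respect to $J^+$, is spanned by $u_0\otimes u_1-u_1\otimes u_0$. Pairing the fourth end on $\ell$ with $(1:0:0)$ gives $\varphi_1=0$. Pair the fourth end $a$ on $C_1$ with $(0:1:1)$. The generator of $W(\Sigma_c)$ takes the value $-u_1(a)u_0$ at $a$, and these values are independent for $c=2,3$. Hence $\varphi_2=\varphi_3=0$.
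\end{proof}

Before adding the blocks, we need two complete intersections containing a line.

\begin{lemma}\label{lem:ci}
Let $\ell\subset\Pp^4$ be a line.
\begin{itemize}
\item[(i)] A general complete intersection of three quadrics containing $\ell$ is a nodal curve $\ell\cup\Gamma$. Here $\Gamma$ is smooth and irreducible, of degree $7$ and genus $3$, and meets $\ell$ at three points.
\item[(ii)] There is a nodal complete intersection of three quadrics $\ell\cup E\cup R$ with the following properties. The curve $E$ is a twisted cubic meeting $\ell$ at one point, $\ell\cup E$ spans $\Pp^4$, and $R$ is a rational normal quartic meeting $\ell\cup E$ at six points.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G\subset\Pp^4$ be a nodal, arithmetically Cohen--Macaulay curve cut out by quadrics. Three general quadrics link $G$ to a smooth curve, which meets $G$ transversally at smooth points. This follows from Bertini's theorem, applied outside $G$ and to the globally generated rank three bundle $\N_G^\vee(2)$. The linked curve is arithmetically Cohen--Macaulay, hence connected. The union has dualizing sheaf $\Oc(1)$, which determines the number of nodes on each rational component.

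For (i), take $G=\ell$. For (ii), take $G=R\cup\ell$, where $\ell$ is a chord of a rational normal quartic $R$. This is a nodal elliptic normal quintic, so it is cut out by quadrics. The linked curve $E$ has degree $3$ and genus $0$. There are three nodes on $\ell$ and six on $R$, and no hyperplane contains six points of $R$.
\end{proof}

\begin{constr}\label{con:X}
{\em Let $C_0\subset\Pp(U)$ be a core and let $0\leq s'\leq k$ be integers, with $s'=k$ in case {\rm (a)} and $s'=0$ in case {\rm (b)}. We construct a nodal curve $X$ in $\Pp(V)=\Pp^r$, where
\[
V=U\oplus Z_1\oplus\dots\oplus Z_k,\qquad r+1=n_0+3k .
\]}

Call an index $i$ \emph{special} if $i\leq s'$, and \emph{ordinary} otherwise. If $i$ is ordinary, let $\Gamma_i=Q_i\subset\Pp(Z_i)$. If $i$ is special, let $\Pi_i\cong\Pp^4$ be the span of $\ell$ and $\Pp(Z_i)$, and let $\ell\cup\Gamma_i\subset\Pi_i$ be a general complete intersection as in Lemma \ref{lem:ci}(i). The curve $X$ is the union of $C_0$, of the curves $\Gamma_i$, and of the following general handles:
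\begin{itemize}
\item six handles joining $\Gamma_i$ to $\Gamma_j$, for each $i<j$;
\item for $i$ ordinary, $2n_0$ handles joining $\Gamma_i$ to $C_0$, distributed on $C_0$ as an ordinary link;
\item for $i$ special, $2n_0-4$ handles joining $\Gamma_i$ to $C_0$, distributed on $C_0$ as a special link without its four ends on $\ell$.
\end{itemize}
Away from its ends, a handle starting on $\Gamma_i$ has non-zero $Z_i$-coordinates, proportional to those of its end on $\Gamma_i$, and it lies outside the span of $\Gamma_i$. It follows that these handles are pairwise disjoint and meet the rest of the curve only at their ends. So $X$ is nodal.

In cases (c), (d), (e) we let $X^+=X\cup C_0^+$.
\end{constr}

\begin{proposition}\label{prop:X}
In cases {\rm (a)}, \dots, {\rm (e)}, the number $\kappa(X)$ is at most
\[
0,\qquad 0,\qquad s',\qquad 2+2k+s',\qquad 1+s'
\]
respectively. Moreover $\kappa(X^+)=0$. In case {\rm (c)}, this last assertion also holds if standard links are used in place of special ones.
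\end{proposition}

\begin{proof}
For each special $i$, specialize the net defining $\ell\cup\Gamma_i$ to a net $\langle Q_i\rangle\oplus Y_i^0$ as in Remark \ref{rem:double}. Specialize the ends on $\Gamma_i$ to general points of $Q_i$. The four pairs of $Y_i^0$ and the limits of the handles joining $\Gamma_i$ to $C_0$ form a general special link $Y_i$. For ordinary $i$, the handles joining $\Gamma_i$ to $C_0$ form an ordinary link $Y_i$. The limits of the handles joining $\Gamma_i$ to $\Gamma_j$ form a link $Y_{ij}$ of six pairs.

Consider a limit of quadrics containing $X$. It contains $C_0$, the conics $Q_i$ and the limits of the handles. For special $i$, its restriction to $\Pi_i$ lies in $\langle Q_i\rangle\oplus Y_i^0$. Hence it belongs to
\[
I=J\oplus\bigoplus_i\langle Q_i\rangle\oplus\bigoplus_iY_i\oplus\bigoplus_{i<j}Y_{ij}.
\]
Apply \eqref{eq:split}. By Lemmas \ref{lem:conic}, \ref{lem:333} and Proposition \ref{prop:core}(i), one obtains
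\[
\kappa(X)\leq\kappa(I)=\kappa(J)+\sum_i\beta(J;Y_i).
\]
The bounds now follow from Proposition \ref{prop:core}(ii). For $X^+$, replace $J$ by $J^+$ and use Proposition \ref{prop:core}(iii).
\end{proof}

\section{Hilbert points of the reducible curves}\label{S:hilb}

In this section we show that $X$ is admissible. We set $s=s'$, except in case (e), where $s=s'+1$. Thus $s$ is the number of canonical curves of genus five in the construction.

\begin{constr}\label{con:skeleton}
{\em We single out a subcurve $S\subset X$, the \emph{skeleton}, obtained by deleting handles.}

Of the handles of the core, keep only $m_1$. Of the other handles, keep the following ones, all distinct:
\begin{itemize}
\item[(1)] for each ordinary $i$, one handle joining $\Gamma_i$ to $\ell$, or to $C_0$ in case (b);
\item[(2)] for each special $i$, three handles joining $\Gamma_i$ to each $\Gamma_j$ with $j\neq i$, and $n_0-2$ handles joining $\Gamma_i$ to $C_1$;
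\item[(3)] in case (e), three handles joining $C_1$ to each $\Gamma_j$.
\end{itemize}
The table in Construction \ref{con:core} shows that $X$ has enough handles for this.

We will need one more skeleton, which we call case (f). Here $n_0=3$, and the core is a pair of lines $\ell\cup C_1$ in the plane $\Pp(U)$. All indices are special, $s=k$, and the handles are general ones as in (2).
\end{constr}

\begin{proposition}\label{prop:skeleton}
In all cases {\rm (a)}, \dots, {\rm (f)}, the skeleton $S$ is a point of $\HH_{s,s(r+1)}$.
\end{proposition}

\begin{proof}
For each special $i$, specialize $\ell\cup\Gamma_i$ to a general curve $\ell\cup E_i\cup R_i$ as in Lemma \ref{lem:ci}(ii). In case (e), also specialize $C_1$ to such a curve $\ell_0\cup E_0\cup R_0$, with $p\in E_0$. We let the ends of the handles tend to general points of the following components.

The handles listed for $i$ in (2) start on $R_i$. In case (e), the handle $m_1$ and the handles in (3) start on $R_0$. Whenever the other end of one of these handles lies on a special $\Gamma_j$, it goes to $E_j$. In case (e), of the four handles in (2) joining $\Gamma_i$ to $C_1$, three end on $E_0$ and one on $\ell_0$.

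The result is a nodal curve $S'$, with the same degree and arithmetic genus as $S$. Therefore it is the flat limit of $S$.

Let $D_i$ be the union of $R_i$ and of the handles starting on it. There are $r-4$ such handles, and by our choice of their ends $D_i$ spans $\Pp^r$. So $D_i$ is a comb. We mark on it the six nodes of the complete intersection which lie on $R_i$, and the far ends of the teeth.

Removing the $s$ combs from $S'$ leaves a connected, non-degenerate, nodal curve $F$ of degree $r$ and genus $0$. The combs are pairwise disjoint, and each of them meets $F$ transversally, exactly at its marked points. Since $H^1(\Oc_F(1))=0$, one has $H^1(\T_{\Pp^r}|_F)=0$. Hence $F\in\HH_{0,0}$ and $H^1(\N_F)=0$.

Now attach the combs one at a time. Let $G$ be the curve obtained so far, and let $(D,\Delta)$ be the next comb. One has the exact sequence
\[
0\to\N_{G\cup D}|_D(-\Delta)\to\N_{G\cup D}\to\N_{G\cup D}|_G\to0,
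\]
and inclusions $\N_D\subset\N_{G\cup D}|_D$ and $\N_G\subset\N_{G\cup D}|_G$ with finite cokernels. By Lemma \ref{lem:attach}(ii) and induction, $H^1(\N_{S'})=0$ and $S'$ is $(s,s(r+1))$-admissible.

The curve $S'$ has degree $(s+1)r$ and genus $s(r+1)$. So it has the same Hilbert polynomial as the curve of $\HH_{s,s(r+1)}$ containing it, and the two coincide. Since $S'$ is a smooth point of the Hilbert scheme, it lies on no other component. Hence $S\in\HH_{s,s(r+1)}$.
\end{proof}

\begin{corollary}\label{cor:genus}
The arithmetic genus of $X$ is
\[
g_s=2s+\frac{r(r-2)}3+\varepsilon,
\]
where $\varepsilon=\frac13,\,0,\,0,\,-\frac23,\,0$ in cases {\rm (a)}, \dots, {\rm (e)} respectively. If $s(r+1)\leq g\leq g_s$, then $X$ contains an $(s,g)$-admissible curve, obtained by deleting $g_s-g$ handles one at a time. Moreover, $X^+$ is $(s,g_s+1)$-admissible.
\end{corollary}

\begin{proof}
Add the missing handles to $S$ one at a time, starting with those of the core, and apply Lemma \ref{lem:attach}(i). It only remains to compute $g_s$.

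The curve $X$ has degree $g_s+r-s$, so $\chi(\Oc_X(2))=g_s-2s+2r+1$. On the other hand, each handle contributes $1$ to $\chi(\Oc_X(2))$, each ordinary $\Gamma_i$ contributes $5$, and each special $\Gamma_i$ contributes $9$. Therefore
\[
\chi(\Oc_X(2))=\chi(\Oc_{C_0}(2))+(5+2n_0)k+6\binom k2 .
\]
In the five cases $\chi(\Oc_{C_0}(2))$ equals $3,5,8,11,16$, that is, $n_0(n_0+2)/3+\varepsilon$. Hence $\chi(\Oc_X(2))=(r+1)(r+3)/3+\varepsilon$, and the formula follows.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

Let $C$ be general in $\HH_{s,g}$. The function $\sigma(s,g)$ decreases by $r-1$ when $g$ increases by one, and
\begin{equation}\label{eq:rho0}
\sigma(s,s(r+1))=r(r-2)\Bigl(\frac{r-1}3-s\Bigr).
\end{equation}
So $\sigma\geq0$ is possible only if $s\leq s_1:=\lfloor(r-1)/3\rfloor$.

\begin{proof}[Proof of Theorem \ref{thm:main}: surjectivity]
Let $s\leq s_1$. Choose the data of Construction \ref{con:X} as follows:
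\[
\begin{array}{l|c|c|c|c}
&\text{core}&k&s'&\sigma(s,g_s)\\ \hline
r=3s+1&\text{(a)}&s&s&0\\
r\equiv2,\ s=0&\text{(b)}&(r-2)/3&0&0\\
r\equiv0&\text{(c)}&(r-3)/3&s&s\\
r\equiv1,\ r>3s+1&\text{(d)}&(r-4)/3&s&2+2k+s\\
r\equiv2,\ s\geq1&\text{(e)}&(r-5)/3&s-1&s
\end{array}
\]
The congruences are modulo $3$, and in each case $s'\leq k$. The last column is computed from $\sigma(s,g_s)=s-(r-1)\varepsilon$. Its entries are non-negative and smaller than $r-1$, so $g_s$ is the largest genus for which $\sigma\geq0$. By Proposition \ref{prop:X}, $\kappa(X)\leq\sigma(s,g_s)$.

Suppose that $\sigma(s,g)\geq0$, i.e.\ that $g\leq g_s$. By Corollary \ref{cor:genus}, Lemma \ref{lem:delete} and \eqref{eq:semi},
\[
\kappa(C)\leq\sigma(s,g_s)+(g_s-g)(r-1)=\sigma(s,g).
\]
Moreover $g-2s\leq(r-1)^2/3$, so $\delta\geq0$. By Theorem \ref{thm:mrc} and Lemma \ref{lem:green}, the image of $\mu$ has dimension
\[
(r+1)\delta-\kappa(C)\geq(r+1)\delta-\sigma=\dim I_3(C).
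\]
Hence $\mu$ is surjective. If $\sigma=0$, it is also injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: injectivity]
Suppose that $\kappa(C)=0$ for some pair $(s,g)$. We may attach to $C$ a handle, or a rational normal curve through $r+2$ general points. By Lemma \ref{lem:attach} and \eqref{eq:semi}, the same vanishing then holds for $(s,g+1)$ and for $(s+1,g+r+1)$.

Let $s\leq s_1$. In cases (a) and (b), $\kappa(C)=0$ for $g=g_s$, as we have just seen. In the other cases $\kappa(C)=0$ for $g=g_s+1$, by Proposition \ref{prop:X} and Corollary \ref{cor:genus} applied to $X^+$. This settles all pairs with $s\leq s_1$ and $\sigma<0$.

For $s>s_1$, it suffices to treat the pair $(s_1+1,(s_1+1)(r+1))$. There are three cases.

\smallskip
\emph{The case $r=3s_1+1$.} The vanishing holds for $(s_1,s_1(r+1))$, by case (a). Hence it holds for the required pair.

\smallskip
\emph{The case $r=3s_1+3$.} Let $S$ be the skeleton of case (c), with $k=s'=s_1$. Let $D$ be the comb whose spine is the line $C_1$ and whose teeth are general lines joining $C_1$ to $S$, two ending on $\ell$ and three on each $\Gamma_i$. There are $2+3k=r-1$ teeth, and $D$ spans $\Pp^r$. Mark three general points of $C_1$ and the far ends of the teeth. By Proposition \ref{prop:skeleton} and Lemma \ref{lem:attach}(ii), $S\cup D$ is $(s_1+1,(s_1+1)(r+1))$-admissible.

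This curve has three handles joining $\ell$ to $C_1$, five joining each $\Gamma_i$ to $C_1$, and six joining $\Gamma_i$ to $\Gamma_j$. So it contains a curve $X^+$ of case (c), built with general standard links. By Proposition \ref{prop:X}, $\kappa(S\cup D)=0$.

\smallskip
\emph{The case $r=3s_1+2$.} Let $S$ be the skeleton of case (f), with $k=s_1$. Construct $D$ as before, but with only one tooth ending on $\ell$. Again $S\cup D$ is $(s_1+1,(s_1+1)(r+1))$-admissible.

Let $w=0$ be the hyperplane spanned by $\ell$ and the planes $\Pp(Z_i)$. The part of $S$ lying in it is a curve $X$ of case (a), whose quadrics in this hyperplane have no linear syzygies. The comb $D$ is non-degenerate and has no component in the hyperplane. So no non-zero element of $I_2(S\cup D)$ is divisible by $w$, i.e.\ restriction to the hyperplane is injective on $I_2(S\cup D)$.

Consider a linear syzygy among the elements of a basis of $I_2(S\cup D)$. Restricting it to the hyperplane, we see that all its coefficients are multiples of $w$. Dividing by $w$, we see that they vanish. Thus $\kappa(S\cup D)=0$.
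\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}: conclusion]
Assertion (i) follows from Lemma \ref{lem:green}, because $\mu$ has maximal rank. If $\delta<0$, then $\sigma<0$ and $C$ lies on no quadric. Together with (i), this proves the first equivalence in (ii).

As for the second, if $3(g-2s)\leq r(r-2)$ then $\sigma\geq0$ by \eqref{eq:sigma}. If $r=3s+1$, then \eqref{eq:rho0} shows that $\sigma\geq0$ exactly when $g=s(r+1)$. Finally, if $\sigma\geq0$ and $r\neq3s+1$, then $s/(r-1)<1/3$. So \eqref{eq:sigma} gives $3(g-2s)<r(r-2)+1$.
\end{proof}

\section{Comments on two special cases}\label{S:comments}

Recall that a line bundle satisfies property $N_1$ if it embeds the curve as a projectively normal curve whose ideal is generated by quadrics. For $s=0$, Theorem \ref{thm:main} replaces the bound $d\geq2g+2$ with the following sharp one.

\begin{corollary}\label{cor:nonspecial}
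A general line bundle of degree $d\geq g+3$ on a general curve of genus $g$ satisfies property $N_1$ if and only if
\[
d\geq g+1+\sqrt{3g+1}.
\]
\end{corollary}

\begin{proof}
For $r=d-g$, this inequality is equivalent to $3g\leq r(r-2)$.
\end{proof}

At the other extreme are the linear series with Brill--Noether number zero. Let $r=3s+1$, $g=s(3s+2)$ and $d=(3s+1)(s+1)$. Farkas \cite{Fa2} considers the locus $\mathcal Z_{g,1}\subset\mathcal M_g$ of curves carrying a line bundle $L\in W^r_d$ with $K_{1,2}(C,L)\neq0$. It is the image of the degeneracy locus of a map between vector bundles of the same rank. Theorem 1.1 of \cite{Fa2} gives its virtual class. It also shows that, for $s\geq2$, the locus is a divisor violating the slope conjecture of Harris and Morrison, provided that this map is generically non-degenerate. The next corollary verifies that hypothesis.

\begin{corollary}\label{cor:koszul}
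For every $s\geq1$, every line bundle in $W^{3s+1}_{(3s+1)(s+1)}$ on a general curve of genus $s(3s+2)$ satisfies property $N_1$. In particular, $\mathcal Z_{s(3s+2),1}$ is a true divisor for every $s\geq2$.
\end{corollary}

\begin{proof}
A general curve carries finitely many such line bundles, and all of them belong to the unique component dominating $\mathcal M_g$. Since $\sigma=0$, Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} concerns a general complete linear series and the first step of the resolution. It does not cover curves which are not linearly normal, nor the properties $N_p$ for $p\geq2$. When the Brill--Noether number is positive, it does not address the stronger conjectures of \cite{AF,FO}, which concern all the linear series on a general curve.
\end{remark}

\end{document}
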